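\documentclass{amsart}
\usepackage{amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lea}{\lessapprox}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[White noise for ILW and its shallow water limit]{Invariance of white noise for the intermediate\\ long wave equation and its shallow water limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

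\begin{abstract}
We construct global dynamics for the intermediate long wave equation on the circle with white noise initial data, at every finite depth and every noise strength, and prove that white noise is invariant. Smooth approximations converge almost surely after a logarithmically divergent Galilei boost. The flow conserves the spectrum of a renormalized Lax operator. By following the ground state of this operator, we also prove that the white noise dynamics converge to those of the Korteweg--de Vries equation in the shallow water limit.
\end{abstract}

\maketitle

\section{Introduction}

Long waves between two fluid layers of total depth $h>0$ are modelled by the intermediate long wave equation
\begin{equation}\tag{ILW}\label{ILW}
\partial_t q=-\mathcal Tq''-\tfrac1hq'-2qq',\qquad \widehat{\mathcal Tf}(n)=i\coth(hn)\widehat f(n)\quad(n\neq0).
\end{equation}
We consider real solutions on $\T=\R/2\pi\Z$. Sending $h\to\infty$ gives the Benjamin--Ono equation. As $h\to0$, the function $u(t,x)=h^{-1}q(3t/h,x)$ formally approaches a solution of
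\begin{equation}\tag{KdV}\label{KdV}
\partial_tu=-u'''-6uu'.
\end{equation}

As \eqref{ILW} is Hamiltonian and conserves $\int q^2$, one expects it to preserve white noise. This is the law $\mu$ of
\[
\xi=\sum_{n\ne0}\xi_ne^{inx},\qquad \xi_{-n}=\overline{\xi_n},
\]
where $\xi_1,\xi_2,\dots$ are independent rotation-invariant complex Gaussians with $\E|\xi_n|^2=\sigma^2$. Almost surely, $\xi\in H^s(\T)$ precisely when $s<-\frac12$. Our aim is to construct a flow for such data, prove that it preserves $\mu$, and identify its shallow water limit. We first review what is known.

Smooth data give global smooth solutions, both for \eqref{ILW} and for Benjamin--Ono \cite{ABFS}. By viewing the former as a perturbation of the latter, well-posedness was obtained in $L^2$ in \cite{IS,CLOP}, and in $H^s(\T)$ for $s>-\frac12$ by Gassot and Laurens \cite{GL}. Harrop-Griffiths, Killip, and Vi\c{s}an \cite{HKV} used a Lax pair to prove time-independent bounds for $-\frac12<s\le0$. The equation is ill-posed for $s<-\frac12$ \cite{CFLOP}, that is, in every Sobolev space that contains white noise. The shallow water limit was justified in $L^2$ by Chapouto, Li, Oh, and Zhao \cite{CLOZ}.

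On the statistical side, Li, Oh, and Zheng \cite{LOZ} constructed the Gibbs measure, together with invariant dynamics without uniqueness. Chapouto, Li, and Oh \cite{CLO} proved invariance of the measures attached to the conservation laws at the levels $H^{k/2}$, $k\geq3$. Both papers treat the shallow water limit. All these measures are at least half a derivative smoother than white noise, which corresponds to $k=0$.

Invariance of white noise for \eqref{KdV} is due to Quastel and Valk\'o \cite{QV}; see also \cite{Oh,KMV}. On the circle, that flow is supplied by the deterministic $H^{-1}$ theory of \cite{KT}. For Benjamin--Ono the deterministic theory ends at $s=-\frac12$ \cite{GKT,KLV,GT}. Tzvetkov \cite{Tz} raised the white noise problem for that equation and found, on the side of the Birkhoff coordinates, the logarithmic renormalization that appears below.

Fix an even function $\rho:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$; the sharp cutoff is allowed. Let $q_N$ be the smooth solution of \eqref{ILW} with
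\begin{equation}\label{data}
q_N(0)=\sum_{n\neq0}\rho(\tfrac nN)\xi_ne^{inx}-c_N,\qquad c_N=\sigma^2\sum_{n\ge1}\tfrac1n\rho(\tfrac nN)^2=\sigma^2\log N+O(1).
\end{equation}

\begin{theorem}\label{T1}
Fix $h,\sigma>0$. There are Borel maps $\Phi_t$, $t\in\R$, defined $\mu$-almost everywhere and independent of $\rho$, with the following properties.

\textup{(i)} Almost surely, $\Phi_0\xi=\xi$ and for all $s<-\frac12$ and $1\le p,T<\infty$, the path $t\mapsto\Phi_t\xi$ belongs to $C(\R;H^s)$ and
\[
\lim_{N\to\infty}\int_{-T}^T\|q_N(t)+c_N-\Phi_t\xi\|_{H^s}^p\,dt=0.
\]

\textup{(ii)} Each $\Phi_t$ preserves $\mu$, and $\Phi_t\circ\Phi_{t'}=\Phi_{t+t'}$ almost surely for each $t,t'\in\R$.
\end{theorem}

The constant $c_N$ amounts to a change of frame. If it is omitted from \eqref{data}, the solution becomes $q_N(t,x-2c_Nt)+c_N$. By (i) and the Riemann--Lebesgue lemma, this tends to zero as a space-time distribution, so the renormalization is necessary. We do not claim that the convergence in (i) is uniform in time.

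Our starting point is the self-adjoint Lax formulation of \cite{HKV}, whose authors note that the pair also occurs in older literature. With $D=-i\partial_x$ and $a_h(n)=n+\frac1{2h}(e^{-2hn}-1)$, it can be written as
\begin{equation}\label{LP}
L_q=a_h(D)-q,\qquad \mathcal P_q=i\bigl(DL_q+L_qD-D^2-(\mathcal Tq')\bigr).
\end{equation}
In \cite{HKV}, the operator $L_q$ is defined for $q\in H^s$ with $s>-\frac12$. After renormalization, both the operator and its conservation laws extend to white noise.

\begin{theorem}\label{T2}
Almost surely, $L_{q_N(0)}$ converges in the norm resolvent sense to a self-adjoint operator $L[\xi]$ that is bounded below and has compact resolvent. For each $t$, the operators $L[\Phi_t\xi]$ and $L[\xi]$ almost surely have the same eigenvalues. The flow $\Phi_t$ is not ergodic.
\end{theorem}

Our last result concerns $h\to0$. By \cite{KT}, the time-$t$ map of \eqref{KdV} extends from smooth functions to a continuous map $\Phi^{\rm KdV}_t$ on $H^{-1}(\T;\R)$.

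\begin{theorem}\label{T3}
Fix $\sigma>0$. Let $\Phi^h$ be the flow of Theorem~\ref{T1} for depth $h$ and noise strength $h\sigma$, and put $u^h(t)=h^{-1}\Phi^h_{3t/h}(h\xi)$. Then for all $t\in\R$, $s<-\frac12$, and $1\le p<\infty$,
\[
\lim_{h\to0}\E\,\bigl\|u^h(t)-\Phi^{\rm KdV}_t\xi\bigr\|_{H^s}^p=0.
\]
\end{theorem}

Let us describe the proofs. The bottom of the spectrum of $L_q$ is conserved. We show that, together with the mean, it controls $q$ in $H^s$ for $s<-\frac12$. Hence $q_N$ remains of size $\kappa=(\log N)^{3/2}$ for all time.

As in \cite{IS,CLOP,GL}, we then regard \eqref{ILW} as a Benjamin--Ono equation with a smoothing force. We study it in the moving frame behind G\'erard's explicit formula \cite{G}. In this frame the equations are of second order in time, so that errors are amplified only by $e^{C\sqrt\kappa}=N^{o(1)}$. The force depends on the Fourier coefficients of the solution, which are unbounded functionals in the limit. A smoothing estimate in time lets us replace them by resolvent matrix elements. We can then compare $q_N$ with a splitting scheme that acts directly on white noise and preserves $\mu$ exactly. (Splitting schemes for \eqref{ILW} are studied as numerical methods in \cite{ACM}.)

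This comparison is not uniform as $h\to0$. For Theorem~\ref{T3} we return to \eqref{LP} and show that the logarithmic derivative of the limiting ground state solves the modified KdV equation. The uniqueness theorem of \cite{MPV} and the Miura map then identify the limit.

\section{Notation and Preliminaries}

We write $\la f,g\ra=\frac1{2\pi}\int_\T f\bar g$, $e_n=e^{inx}$, and $f_n=\widehat f(n)=\la f,e_n\ra$. The $H^s$ norm is $\|\cdot\|_s$, while $\|\cdot\|$ is the $L^2$ norm or the operator norm on $L^2$. The sharp projection to frequencies in $I$ is $P_I$. For dyadic $K\geq1$, $P_K$ projects to $K\le|n|<2K$, and $P_{<K}$, $P_{\geq K}$, etc.\ refer to $|n|$. Eigenvalues are listed with multiplicity as $\lambda_0\le\lambda_1\le\cdots$.

Let $\Pi=P_{[0,\infty)}$ and $H^s_+=\Pi H^s$. On $L^2_+$ we use the Toeplitz operators $T_uf=\Pi(uf)$, the shift $S=T_{e_1}$, and the Benjamin--Ono Lax operator $\LL_u=D-T_u$.

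Given a large dyadic $N$, we set
\[
\ell=\log N,\qquad \kappa=\ell^{3/2},\qquad M=N^{1/25},\qquad z=iM.
\]
We write $A\lea B$ or $A=\tO(B)$ if $|A|\le C\ell^CB$. Constants may depend on $\sigma$, $s$, $T$, and (before Section~\ref{S:KdV}) $h$, but never on $N$. An event holds \emph{with overwhelming probability} if it fails with probability $O_A(N^{-A})$ for every $A$.

A \emph{regularization at scale $N$} is $w=\sum\rho_n\xi_ne_n$, where $\rho_n=\rho_{-n}\in[0,1]$ is deterministic, equals $1$ for $|n|\le N$, and vanishes for $|n|>4N$. We put $c=c(w)=\sigma^2\sum_{n\geq1}\rho_n^2/n$. Before Section~\ref{S:KdV}, a prime on $w$, or on an object built from it, refers to a second regularization or trajectory.

\begin{lemma}\label{L:prob}
Let $w,w'$ be regularizations at scale $N$ and let $s<-\frac12$. With overwhelming probability, for all intervals $I\subset\Z$ and all $f,g\in H^{1/2}$,
\begin{gather}
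\|\xi\|_s\le\ell,\qquad \|P_Iw\|_{L^\infty}\le\ell\,(\#I)^{1/2},\label{sup}\\
|\la wf,g\ra|\lea\|f\|_{1/2}\|g\|+\|f\|\|g\|_{1/2},\label{bil}\\
|\la wf,f\ra|\lesssim\ell^{-1/40}\la(|D|+\kappa)f,f\ra.\label{form}
\end{gather}
Likewise, with overwhelming probability, for any $N^{O(1)}$ deterministic choices of $\chi\in\ell^2(\Z)$, $j,j'\in\Z$, and $v,v'\in\{w,w'\}$,
\begin{equation}\label{chaos}
\Bigl|\sum_n\chi(n)\bigl(v_{n-j}\overline{v'_{n-j'}}-\E\, v_{n-j}\overline{v'_{n-j'}}\bigr)\Bigr|\le(\log N)^2\|\chi\|_{\ell^2}.
\end{equation}
The expectation here vanishes unless $j=j'$.
\end{lemma}

\begin{proof}
The first bound is Fernique's theorem. The second follows from Gaussian tails on a grid of $O(N)$ points, Bernstein's inequality, and a union bound. Each summand in \eqref{chaos} shares a Gaussian with only boundedly many others, so the variance is $O(\|\chi\|_{\ell^2}^2)$. Quadratic polynomials in Gaussians have exponential tails, which gives \eqref{chaos}.

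As $w_0=0$,
\[
\la wf,g\ra=\sum_K\la(P_{<4K}w)P_{<2K}f,P_Kg\ra+\la(P_{<4K}w)P_Kf,P_{<K}g\ra.
\]
For $p\in\{12,\infty\}$, the inequalities of H\"older and Sobolev therefore give
\[
|\la wf,g\ra|\lesssim[w]_p\bigl(\|f\|_{1/p}\|g\|_{1/2}+\|f\|_{1/2}\|g\|_{1/p}\bigr),\quad [w]_p^2:=\sum_K\tfrac1K\|P_{<4K}w\|_{L^p}^2.
\]
By \eqref{sup}, $[w]_\infty\lea1$, which is \eqref{bil}. Next, $\E[w]_{12}^2\lesssim\ell$, and $[w]_{12}\lesssim\|w\|$ by Bernstein. Gaussian concentration gives $[w]_{12}\le\ell^{3/5}$ outside an event of probability $\exp(-\ell^{6/5}/C)$. Since $\|f\|_{1/12}\lesssim\ell^{-5/8}\|(|D|+\kappa)^{1/2}f\|$, we obtain \eqref{form}.
\end{proof}

The \emph{good event} is the event that these bounds hold for $w$ and $w'$, with the polynomially many instances of \eqref{chaos} that are used below.

We shall also use the following consequence of Lusin's theorem. If $\eta_n\to\eta$ in probability, all have law $\mu$, and $F$ is a Borel map into a separable metric space, then
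\begin{equation}\label{lusin}
F(\eta_n)\to F(\eta)\quad\text{in probability.}
\end{equation}
In particular, composition of $\mu$-preserving maps is continuous for convergence in probability.

By \cite[Theorem 3.2]{HKV}, rescaled to period $2\pi$, smooth solutions of \eqref{ILW} satisfy $\partial_tL_q=[\mathcal P_q,L_q]$ as an identity of Fourier matrices. We record what we need from this. Put $\gamma(n)=2hn/(1-e^{-2hn})$, with $\gamma(0)=1$.

\begin{lemma}\label{L:smooth}
Let $q$ be a smooth solution of \eqref{ILW} with mean $q_0$.

\textup{(i)} The eigenvalues of $L_{q(t)}$ do not depend on $t$. If $L_{q(0)}\geq-\kappa$, then $\sup_t\|q(t)\|_s\lesssim\kappa+|q_0|$ for every $s<-\frac12$.

\textup{(ii)} Every normalized ground state $\psi$ obeys $\|e^{-hD}\psi\|^2\le\gamma(1)$.

\textup{(iii)} If $E=\lambda_0(L_q)$ is simple, there are normalized ground states $\psi(t)$ with
\[
\partial_t\psi=i\bigl[2ED\psi-D^2\psi+\tfrac1h\bigl(\gamma(D)(q-q_0)\bigr)\psi\bigr].
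\]
\end{lemma}

\begin{proof}
If $L_q\psi=E\psi$, then $\psi$ and $e^{-2hD}\psi$ are smooth, by bootstrapping the equation. So the Lax equation extends to $\la(\partial_tL_q)\psi,f\ra=\la\mathcal P_q\psi,(E-L_q)f\ra$ for all $f$ in the domain of $L_q$. The compression of the bounded operator $\partial_tL_q$ to each eigenspace thus vanishes, and the eigenvalues are constant.

Let $\phi$ be real and small in the algebra $H^{-s}$. Put $g=\log(1+\phi)$ and $f=\exp(\Pi g-\frac12g_0)$. Then $f\in H^{-s}_+$ has bounded norm and $|f|^2=1+\phi$. As $a_h(n)\le n$ for $n\ge0$, the bound $\la L_qf,f\ra\geq-\kappa\|f\|^2$ yields $\la q,\phi\ra\le C\kappa-q_0$. Duality gives (i).

For (ii), note that $0\le\la(L_q-\lambda_0)e_1\psi,e_1\psi\ra=1-\|e^{-hD}\psi\|^2/\gamma(1)$.

For (iii), take any $C^1$ family of normalized ground states. By the first paragraph, $\partial_t\psi-\mathcal P_q\psi$ is a multiple of $\psi$, necessarily an imaginary one. Using $L_qD\psi=ED\psi+(Dq)\psi$ in \eqref{LP} and adjusting the phase gives the claim.
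\end{proof}

\section{Renormalization of the Lax operators}

We treat three families together. Let $H$ be the compression of $a(D)-w+\alpha c(w)$ to frequencies $n\geq-J$, in one of these cases:
\begin{itemize}
\item[(a)] $a(n)=n$, $\alpha=1$, and $J=0$, so that $H=\LL_{w-c}$;
\item[(b)] $a=a_h$, $\alpha=1$, and $0\le J\le\infty$; we then write $H=L^J_{w-c}$;
\item[(c)] $a=a_h/h$, $\alpha=h\le1$, and $J=\infty$.
\end{itemize}
In each case $1+a(n)\gtrsim|n|$ on the relevant frequencies, $a(n)\gtrsim n^2$ on the negative ones, and $|\alpha a(n)-n|\le\frac1{2h}$ for $n\geq0$. By \eqref{form}, on the good event and for large $N$,
\begin{equation}\label{equiv}
\tfrac12(a(D)+\kappa)\le H+\kappa\le2(a(D)+\kappa).
\end{equation}
The next proof describes high frequencies in terms of low ones, in the spirit of the construction of the Anderson Hamiltonian in \cite{AC}.

\begin{lemma}\label{L:res}
On the good event, if $\zeta\geq\kappa$, or if $\zeta\in i\R$ and $|\zeta|\geq1$, then
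\begin{equation}\label{res}
\|(H+\zeta)^{-1}-(H'+\zeta)^{-1}\|+(1+n)^{-4}|\lambda_n(H)-\lambda_n(H')|\lea(1+\tfrac1h)N^{-1/2}.
\end{equation}
The constants are independent of $J$, and in case \textup{(c)} they are independent of $h$.
\end{lemma}

\begin{proof}
By the resolvent identity, \eqref{equiv}, and the min-max principle, it suffices to treat the resolvents at $\zeta=\kappa$. Write $\eps=(1+\frac1h)N^{-1/2}$ and $b=w'-w$. For unit vectors $f,f'$, let $\psi=(H+\kappa)^{-1}f$ and $\psi'=(H'+\kappa)^{-1}f'$. These are bounded in $H^{1/2}$, and we must show that
\begin{equation}\label{goal}
\la b\psi,\psi'\ra=\alpha(c'-c)\la\psi,\psi'\ra+\tO(\eps).
\end{equation}

Split $\psi=\psi_{lo}+\psi_{hi}$ with $\psi_{lo}=P_{<N/2}\psi$, and likewise $\psi'$. The low-low term in \eqref{goal} vanishes, and the high-high term is $\tO(\eps)$ by \eqref{bil}. The equation for $\psi$ gives $\|D\Pi\psi-\alpha\Pi(w\psi)\|\lea1+\frac1h$. Moreover, $(1-\Pi)\psi$ is bounded in $H^1$ by \eqref{equiv}. Using \eqref{bil} once more, we find
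\[
\bigl\|\psi_{hi}-\alpha D^{-1}P_{[N/2,\infty)}(w\psi_{lo})\bigr\|_{1/2}\lea\eps.
\]
Consequently,
\[
\la b\psi_{hi},\psi'_{lo}\ra=\alpha\sum_{|j|,|j'|<N/2}\psi_j\overline{\psi'_{j'}}\sum_{n\geq N/2}\frac{w_{n-j}\overline{b_{n-j'}}}n+\tO(\eps).
\]
By \eqref{chaos}, the inner sum is $\delta_{jj'}\sigma^2\sum_{m>N}\rho_m(\rho'_m-\rho_m)/(m+j)+\tO(N^{-1/2})$. The error is acceptable since $\sum_{|j|<N}|\psi_j|\lea1$. Replacing $m+j$ by $m$ costs $O(|j|/N)$, which is acceptable too. Thus
\[
\la b\psi_{hi},\psi'_{lo}\ra=\alpha\sigma^2\la\psi,\psi'\ra\sum_{m>N}\frac{\rho_m(\rho'_m-\rho_m)}m+\tO(\eps).
\]
The remaining term gives the same expression with $\rho'_m(\rho'_m-\rho_m)$ in the numerator. Adding the two proves \eqref{goal}.
\end{proof}

\begin{prop}\label{P:limit}
Almost surely, the operators $H$ built from $w=P_{\le N}\xi$ converge in the norm resolvent sense to a self-adjoint operator $H[\xi]$ that is bounded below and has compact resolvent. The regularizations \eqref{data} have the same limit. With overwhelming probability, \eqref{res} holds for imaginary $\zeta$ with $H[\xi]$ in place of $H'$.
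\end{prop}

\begin{proof}
Sum \eqref{res} over dyadic scales and apply Borel--Cantelli. For \eqref{data}, there are only $N$ regularizations to consider at scale $N$. The limits $R(\zeta)$ are compact and satisfy the resolvent identity and $R(\zeta)^*=R(\bar\zeta)$. By \eqref{equiv}, $\|z(H+z)^{-1}e_k-e_k\|\lea_kM^{-1/2}$, so $zR(z)e_k\to e_k$ as $N\to\infty$. Thus $R(\zeta)$ has dense range and is the resolvent of a self-adjoint operator. The numbers $\lambda_0(H)$ converge, so this operator is bounded below and its eigenvalues are the limits of $\lambda_n(H)$.
\end{proof}

We denote the limits in cases (a) and (b) by $\LL[\xi]$ and $L^J[\xi]$, with $L[\xi]=L^\infty[\xi]$. For smooth real $\phi$ of mean zero, the definition gives
\begin{equation}\label{shift}
\LL[\xi+\phi]=\LL[\xi]-T_\phi,\qquad L[\xi+\phi]=L[\xi]-\phi.
\end{equation}
For smooth $u$ we have $\lambda_n(L^J_u)\downarrow\lambda_n(L_u)$ as $J\to\infty$. Since \eqref{res} is uniform in $J$,
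\begin{equation}\label{Jlim}
\lim_{J\to\infty}\lambda_n(L^J[\xi])=\lambda_n(L[\xi])\quad\text{almost surely.}
\end{equation}

To recover a potential from an operator $\mathcal A$ on $L^2_+$, we use
\[
\mathcal O_k(\mathcal A)=z^2\la(\mathcal A+z)^{-1}e_0,e_k\ra,\qquad k\geq1.
\]

\begin{lemma}\label{L:obs}
Let $\psi=z(\LL_{w-c}+z)^{-1}e_0$ and $g=z(D+z)^{-1}\Pi w$. On the good event, for all $y\in H^{1/2}_+$ orthogonal to $e_0$,
\begin{equation}\label{obs}
\|\psi-e_0\|\lea M^{-1/2}\quad\text{and}\quad|\la z\psi-g,y\ra|\lea M^{-1/2}\|y\|_{1/2}.
\end{equation}
With overwhelming probability,
\begin{equation}\label{recover}
|\mathcal O_k(\LL[\xi])-\xi_k|\lea k^2M^{-1/2}\quad\text{for all }k\geq1.
\end{equation}
In particular, $\xi\mapsto\LL[\xi]$ is injective on a Borel set of full measure.
\end{lemma}

\begin{proof}
Put $\phi=\psi-e_0$. The spectral theorem and \eqref{equiv} give $\|\phi\|_{1/2}\lea1$ and $\|\phi\|\lea M^{-1/2}$. The equation for $\psi$ reads
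\[
\phi=(D+z)^{-1}\Pi w+r,\qquad r=(D+z)^{-1}(T_w\phi-c\psi).
\]
The operator $(D+z)^{-1}$ has norm $O(1)$ from $H^{-1/2}$ to $H^{1/2}$, and norm $O(M^{-1/2})$ from $L^2$ to $H^{1/2}$. So \eqref{bil} yields $\|r\|_{1/2}\lea M^{-1/2}$. The vector $\tilde y=\bar z(D+\bar z)^{-1}y$ is orthogonal to $e_0$, and hence
\[
\la z\psi-g,y\ra=\la T_w\phi-c\phi,\tilde y\ra=\sum_{j=1}^{8N}\overline{\tilde y_j}\sum_{n\geq1}\frac{w_n\overline{w_{n-j}}}{n+z}+\tO\bigl(M^{-1/2}\|y\|_{1/2}\bigr).
\]
The inner sum is $\tO(M^{-1/2})$ by \eqref{chaos}. This proves \eqref{obs}.

For $k\le N$, we get \eqref{recover} by taking $y=e_k$ and using Proposition~\ref{P:limit}. For $k>N$, it follows from $|\mathcal O_k|\le M$ and $|\xi_k|\lea k$.
\end{proof}

\section{Stability of forced trajectories}

We write \eqref{ILW} as $\partial_tu=\mathsf B(u)+\KK u$, where
\[
\mathsf B(u)=\partial_x\bigl(|D|u-\tfrac1hu-u^2\bigr),\qquad(\KK u)_k=i\omega_ku_k,\qquad\omega_k=k^2(\coth hk-\sgn k).
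\]
Thus $\partial_tu=\mathsf B(u)$ is the Benjamin--Ono equation with a drift, and $|\omega_k|\lesssim k^2e^{-2h|k|}$. Throughout this section we work on the good event at scale $N$ and on a fixed interval $[0,T]$.

\begin{definition}
Let $f(t)$ be real with mean zero and $|f_k(t)|\le Fe^{-h|k|}$, where $1\le F\lesssim\kappa$. A \emph{forced trajectory} is a right-continuous path of smooth functions with $u(0)=w-c$ and
\[
du=\mathsf B(u)\,dt+f\,d\mm.
\]
Here either $\mm$ is Lebesgue measure and $f$ is smooth, or $\mm=\tau\sum_{j\geq1}\delta_{j\tau}$. In the latter case we call $u$ \emph{kicked}.
\end{definition}

Define a skew-adjoint operator $B_u$ with domain $H^2_+$ by
\[
\la B_ue_n,e_m\ra=i\bigl(n^2-\tfrac nh\bigr)\delta_{mn}-2i\min(m,n)u_{m-n}.
\]
With $\beta=1-\frac1h$, we have $B_ue_0=0$ and
\begin{equation}\label{alg}
S^*\LL_uS=\LL_u+1,\qquad[S^*,B_u]=i(2\LL_u+\beta)S^*,\qquad[B_u,\LL_u]=-T_{\mathsf B(u)}.
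\end{equation}
Up to the drift, these are the identities behind \cite{G}. They can be checked on matrix entries. For the quadratic part of the last one, extend the sum over the intermediate index $p$ to $\Z$ and symmetrize under $p\mapsto m+n-p$.

Let $U$ be the unitary solution of $\partial_tU=B_{u(t)}U$ with $U(0)=1$, continued continuously across kicks. Here and below, propagators exist and preserve the common domain of their generators by Kato's theorem. Set
\[
\Lambda=U^*\LL_uU,\qquad\Sigma=U^*S^*U,\qquad y^k=U^*e_k=\Sigma^{*k}e_0.
\]
The vectors $y^k$ are orthonormal and $y^0=e_0$. By \eqref{alg},
\begin{equation}\label{frame}
\Lambda(t)=\Lambda_0+V(t),\qquad V(t)=-\int_{(0,t]}\sum_{k\geq1}\bigl(f_k\Sigma^{*k}+\overline{f_k}\Sigma^k\bigr)\,d\mm,
\end{equation}
where $\Lambda_0=\LL_{w-c}$. Moreover, $\Sigma(t)=W(t,0)S^*$, where $W(t,t')$ is the unitary propagator generated by $i(2\Lambda(t)+\beta)$.

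With $g$ as in Lemma~\ref{L:obs} and $k\geq1$, we shall compare
\begin{equation}\label{Q}
u_k(t)=\la\Pi w-Ve_0,y^k\ra\quad\text{with}\quad Q_k(t):=\la g-Ve_0,y^k\ra.
\end{equation}
The first formula holds because $u_k=-\la\Lambda e_0,y^k\ra$. We use the norms
\[
\|v\|_X^2=\sum_{n\geq0}\bigl(1+\tfrac n\kappa\bigr)|v_n|^2,\qquad\|v\|_Y^2=\sum_{n\geq0}\bigl(1+\tfrac{\min(n,4N)}\kappa\bigr)|v_n|^2.
\]
It is important that the next lemma loses no logarithms.

\begin{lemma}\label{L:frame}
On each of $L^2_+$, $X$, and $Y$, the operators $W(t,t')$ have norm $O(1)$, the operators $\Sigma^k$ and $\Sigma^{*k}$ have norm $O(k)$, and $V$ has norm $O(\kappa)$. Moreover, for $k\geq1$,
\[
\|y^k\|_X\lesssim k^{1/2},\qquad|\la\Pi w,v\ra|+|\la g,v\ra|\lesssim\kappa\|v\|_Y,\qquad|u_k|+|Q_k|\lesssim\kappa k^{1/2}.
\]
\end{lemma}

\begin{proof}
As an operator on $L^2_+$, $V$ has total variation $O(\kappa)$. By \eqref{equiv}, the form $\mathfrak q_t(v)=\kappa^{-1}\la(\Lambda(t)+C\kappa)v,v\ra$ is therefore comparable to $\|v\|_X^2$ for a suitable $C$. The quantity $\mathfrak q_t(W(t,t')v)$ changes only through $dV$, and so by $O(\|v\|^2)$ in total. This bounds $W$ on $X$.

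By \eqref{alg}, $\mathfrak q_t(\Sigma^{*k}v)=\mathfrak q_t(v)+k\kappa^{-1}\|v\|^2$. This bounds $\Sigma^{*k}$ and $y^k$. It also gives
\[
\|\Sigma^kv\|_X\lesssim\|\Sigma^{*k}\Sigma^kv\|_X=\Bigl\|v-\sum_{j<k}\la v,y^j\ra y^j\Bigr\|_X\lesssim k\|v\|_X.
\]
The bound on $V$ now follows from \eqref{frame}. All these bounds pass to $Y$, because
\[
\|v\|_Y\simeq\inf_{v=a+b}\|a\|_X+(N/\kappa)^{1/2}\|b\|.
\]
Finally, polarizing \eqref{form} against $e_0$ gives $\sum_{n\geq1}|w_n|^2/(n+\kappa)\lesssim\kappa$. As $|g_n|\le|w_n|$ and $w_n=0$ for $n>4N$, the remaining claims follow.
\end{proof}

\begin{lemma}\label{L:smoothing}
For every forced trajectory and all $k\geq1$,
\begin{align}
\sup_t|\mathcal O_k(\LL_{u(t)})-Q_k(t)|&\lea kM^{-1/2},\label{OQ}\\
\|u_k-Q_k\|_{L^2(0,T)}&\lea k^2M^{-1/4}.\label{uQ}
\end{align}
\end{lemma}

\begin{proof}
Write $y=y^k$. With $\psi$ as in Lemma~\ref{L:obs}, the resolvent identity gives
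\[
\mathcal O_k(\LL_u)=\la z\psi,y\ra-\la V\psi,\bar z(\Lambda+\bar z)^{-1}y\ra.
\]
Since $\|\bar z(\Lambda+\bar z)^{-1}y-y\|\lea kM^{-1/2}$, the bound \eqref{OQ} follows from \eqref{obs}.

For \eqref{uQ}, we use the matrix of $B_u$ to write $\partial_ty=-U^*B_ue_k$ as
\[
\partial_ty=-2ik\Lambda y+i\bigl(k^2+\tfrac kh\bigr)y-2i\sum_{m<k}(k-m)u_{m-k}\,y^m.
\]
By Lemma~\ref{L:frame}, this takes the form $\partial_ty=-2ik(D-T_w)y+G$ with $\|G\|\lea k^2$. In particular, $\|\partial_ty\|_{-1/2}\lea k^2$.

Now $u_k-Q_k=\sum_{K\le4N}\la a^K,y\ra$, where $a^K=P_KD(D+z)^{-1}\Pi w$. The Fourier coefficients of $a^K$ are $\tO(\theta_K)$, with $\theta_K=K/(K+M)$. Fix $K$ and put
\[
v=P_K\bigl(y-D^{-1}T_wP_{<K}y\bigr).
\]
As $y\perp e_0$, \eqref{chaos} gives
\[
\la a^K,y-v\ra=\sum_{1\le j<K}\overline{y_j}\sum_{K\le n<2K}\frac{w_n\overline{w_{n-j}}}{n+z}=\tO\bigl(k\theta_KK^{-1/2}\bigr).
\]
On the other hand,
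\[
\partial_tv+2ikDv=2ikP_KT_wP_{\geq K}y+P_KG-P_KD^{-1}T_wP_{<K}\partial_ty.
\]
By \eqref{bil}, $\|P_KT_w\phi\|\lea\|\phi\|_{1/2}+K^{1/2}\|\phi\|$. Hence the right-hand side above is $\tO(k^2)$ in $L^2$, and $\|v\|\lea kK^{-1/2}$.

Parseval's identity in time gives $\|\la a^K,e^{-2iktD}\phi\ra\|_{L^2(I)}\lea\theta_K\|\phi\|$ whenever $|I|\le\pi$. So if $|I|\le K^{-1/2}$, Duhamel's formula and Minkowski's inequality yield
\[
\|\la a^K,v\ra\|_{L^2(I)}\lea k^2\theta_KK^{-1/2}.
\]
Covering $[0,T]$ by $O(K^{1/2})$ such intervals gives the bound $k^2\theta_KK^{-1/4}$ on $[0,T]$. Summing in $K$ proves \eqref{uQ}.
\end{proof}

We measure how nearly a forced trajectory solves \eqref{ILW} by its \emph{defect}
\[
\mathcal E=\sum_{k\geq1}k\int_{(0,T]}|f_k-i\omega_kQ_k|\,d\mm.
\]
Given two trajectories and $\zeta\in i\R$ with $|\zeta|\geq1$, we put
\[
\Delta(t,t')=\sup_{j,k\geq0}(1+j+k)^{-4}\bigl|\bigl\la\bigl[(\LL_{u(t)}+\zeta)^{-1}-(\LL_{u'(t')}+\zeta)^{-1}\bigr]e_j,e_k\bigr\ra\bigr|.
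\]

\begin{prop}\label{P:stab}
Let $u,u'$ be forced trajectories at scale $N$. The following bounds hold uniformly in $\zeta$ and in $t,t'\in[0,T]$.

\textup{(i)} If $u$ and $u'$ receive the same kicks and $F\tau^2\le1$, then $\Delta(t,t)\le N^{-1/10+o(1)}$.

\textup{(ii)} If $w=w'$, $\mm$ is Lebesgue measure, and $u'$ is kicked with $\tau\le N^{-2}$, then for $|t-t'|\le\tau$,
\[
\Delta(t,t')+\sup_{k\geq1}k^{-3}|Q_k(t)-Q_k'(t')|\le N^{o(1)}\bigl(\mathcal E+\mathcal E'+N^{-1/2}\bigr).
\]
\end{prop}

\begin{proof}
Let $\|\cdot\|_*$ be the operator norm from $X$ to $L^2_+$ in case (i), and from $X$ to $Y$ in case (ii). Put
\[
\mathsf d(t)=\|W(t,0)-W'(t,0)\|_*+\|W(0,t)-W'(0,t)\|_*,\qquad\mathsf v(t)=\|V(t)-V'(t)\|_*.
\]
Telescoping and Lemma~\ref{L:frame} give
\begin{equation}\label{powers}
\|\Sigma^k-(\Sigma')^k\|_*+\|\Sigma^{*k}-(\Sigma')^{*k}\|_*\lesssim k^3\mathsf d.
\end{equation}
The matrix elements in $\Delta$ are $\la(\Lambda+\zeta)^{-1}y^j,y^k\ra$. We apply the resolvent identity to them, writing $\Lambda_0'-\Lambda_0$ as $(\Lambda_0'+\kappa)[(\Lambda_0+\kappa)^{-1}-(\Lambda_0'+\kappa)^{-1}](\Lambda_0+\kappa)$. With \eqref{res} and \eqref{powers}, this yields
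\begin{equation}\label{Delta}
\Delta\lea\mathsf d+\mathsf v+N^{-1/2}.
\end{equation}

(i) Let $A=N^{1/5}$ and $\mathcal I=A^2(\Lambda_0'+A)^{-1}(\Lambda_0+A)^{-1}$. Then $\|\mathcal I-1\|_*\lea A^{-1/2}$ by \eqref{equiv}, while
\[
\|\mathcal I\Lambda_0-\Lambda_0'\mathcal I\|=A^2\|(\Lambda_0'+A)^{-1}-(\Lambda_0+A)^{-1}\|\lea N^{-1/10}
\]
by \eqref{res}. The $r$-derivative of $W'(t_1,r)\mathcal IW(r,t_2)$ is
\[
2iW'(t_1,r)\bigl[\mathcal I\Lambda_0-\Lambda_0'\mathcal I+(\mathcal I-1)V-V'(\mathcal I-1)+V-V'\bigr]W(r,t_2).
\]
Integrating this, and using \eqref{frame} and \eqref{powers}, we find some $\eps\lea N^{-1/10}$ with
\[
\mathsf d(t)\lesssim\eps+\int_0^t\mathsf v\,dr,\qquad\mathsf v(t)\lesssim F\int_{(0,t]}\mathsf d\,d\mm.
\]
As $\int_{(0,t]}e^{\lambda r}d\mm\le(\tau+\lambda^{-1})e^{\lambda t}$, the finite number $Z=\sup_te^{-\lambda t}\mathsf d(t)$ satisfies $Z\lesssim\eps+F\lambda^{-1}(\tau+\lambda^{-1})Z$. Taking $\lambda$ to be a large multiple of $\sqrt F$ gives $\mathsf d\lesssim\eps e^{C\sqrt\kappa}$. Since $e^{C\sqrt\kappa}=N^{o(1)}$, the claim follows from \eqref{Delta}.

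(ii) Let $\mathcal F(t)$ be the sum of $\sum_{k\geq1}i\omega_kQ_k\Sigma^{*k}$ and its adjoint. By \eqref{Q}, \eqref{powers}, and Lemma~\ref{L:frame},
\begin{equation}\label{Lip}
\sup_kk^{-3}|Q_k-Q_k'|+\|\mathcal F-\mathcal F'\|_*\lesssim\kappa\mathsf d+\mathsf v.
\end{equation}
The bounds \eqref{Delta} and \eqref{Lip} apply equally to a single trajectory at two times with $|t-t'|\le\tau$. In that case $\|V(t)-V(t')\|_*\lesssim\kappa\tau$, and unitarity gives
\[
\|W(t,t')v-v\|^2=2\operatorname{Re}\la v-W(t,t')v,v\ra\lesssim\kappa\tau\|v\|_X^2.
\]
As $\|\cdot\|_Y\lesssim N^{1/2}\|\cdot\|$, all the quantities in \eqref{Delta} and \eqref{Lip} change by $\tO(N^{-1/2})$ over one time step. So we may assume $t=t'$, and \eqref{frame} gives
\[
\Bigl\|V(t)+\int_0^t\mathcal F\,dr\Bigr\|_*+\Bigl\|V'(t)+\int_0^t\mathcal F'\,dr\Bigr\|_*\le\eps
\]
for some $\eps\lea\mathcal E+\mathcal E'+N^{-1/2}$. Together with Duhamel's formula and \eqref{Lip}, this shows
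\[
\mathsf d(t)\lesssim\int_0^t\mathsf v\,dr,\qquad\mathsf v(t)\lesssim\eps+\int_0^t(\kappa\mathsf d+\mathsf v)\,dr.
\]
Gronwall's inequality now gives $\mathsf v+\sqrt\kappa\,\mathsf d\lesssim\eps e^{C\sqrt\kappa}$, which suffices.
\end{proof}

\section{Invariance and conservation of the spectrum}

We begin by constructing the nonlinear substep of our splitting scheme. The fact that the flows generated by the eigenvalues of $\LL_u$ rotate phases goes back to \cite{GK}; we derive the version we need directly.

\begin{prop}\label{P:Psi}
For each $t\in\R$ there is a $\mu$-preserving Borel map $\Psi_t$ with the following property for almost every $\xi$. If smooth solutions of $\partial_tu^n=\mathsf B(u^n)$ satisfy $\LL_{u^n(0)}\to\LL[\xi]$ in the strong resolvent sense, then $\LL_{u^n(t)}\to\LL[\Psi_t\xi]$ in that sense. Moreover, $\Psi_{-t}\Psi_t\xi=\xi$ almost surely.
\end{prop}

\begin{proof}
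For self-adjoint $\mathcal A$ on $L^2_+$, define the array
\[
r_{jk}(t,\mathcal A)=\la\Sigma^k(\mathcal A+i)^{-1}\Sigma^{*j}e_0,e_0\ra,\qquad\Sigma=e^{it(2\mathcal A+\beta)}S^*.
\]
Its entries are bounded by $1$ and continuous under strong resolvent convergence. The array $r(0,\mathcal A)$ is the matrix of $(\mathcal A+i)^{-1}$. For smooth solutions, \eqref{frame} with $f=0$ gives $r(t,\LL_{u(0)})=r(0,\LL_{u(t)})$.

We claim that the law of $r(t,\LL[\xi])$ does not depend on $t$. Granting this, we define $\Psi_t$ by $r(0,\LL[\Psi_t\xi])=r(t,\LL[\xi])$. This is possible by Lemma~\ref{L:obs}, since injective Borel maps have Borel images and Borel inverses. The stated convergence follows because weak convergence of resolvents at $i$ to the resolvent of a self-adjoint operator is automatically strong. Applying it twice gives the last assertion.

To prove the claim, note that the first identity in \eqref{alg} and the min-max principle give $\lambda_{n+1}\geq\lambda_n+1$ for $\LL_u$, and hence for $\LL[\xi]$. Let $\pi_n$ be the eigenprojections. Fix $m$, and in the definition of $r_{jk}$ replace $\Sigma$ by
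\[
\Sigma_\vartheta=\sum_{n\le m}e^{i\vartheta_n}\pi_nS^*,\qquad\vartheta\in\R^{m+1}.
\]
Any monomial in the resulting entries and their conjugates is a trigonometric polynomial $\sum_\nu G_\nu(\mathcal A)e^{i\nu\cdot\vartheta}$. We will show that
\begin{equation}\label{vanish}
\E\,G(\LL[\xi])=0\quad\text{for}\quad G=G_\nu\exp\Bigl(it\sum_{n\le m}\nu_n(2\lambda_n+\beta)\Bigr),\quad\nu\neq0.
\end{equation}
Then the expectation of the monomial at $\vartheta_n=t(2\lambda_n+\beta)$ does not depend on $t$. Letting $m\to\infty$ shows the same for all moments of the array, which proves the claim.

Choose $n$ with $\nu_n\neq0$. Let $u$ be smooth and let $\varphi$ be a normalized $n$th eigenfunction of $\LL_u$. Then $(D-u-\lambda_n)\varphi=p$, where $p=-(1-\Pi)(u\varphi)$, and so $\LL_uT_\varphi=T_\varphi(D+\lambda_n)+T_p$. For $\mathcal C=T_\varphi T_{\bar\varphi}$, this gives
\[
[\LL_u,\mathcal C]=T_{p\bar\varphi-\varphi\bar p}=T_{D|\varphi|^2}.
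\]
Also, $\mathcal C-S\mathcal CS^*=\pi_n$. Thus the skew-adjoint operator $A=iS\mathcal CS^*$ satisfies
\[
Ae_0=0,\qquad[S^*,A]=i\pi_nS^*,\qquad[A,\LL_u]=-T_b,\quad\text{where }b=\partial_x|\varphi|^2.
\]
If we vary $u$ in the direction $b$, the eigenvalues are stationary, and the resolvent and the $\pi_j$ vary by their commutators with $A$. Hence $\Sigma_\vartheta$ varies by $[A,\Sigma_\vartheta]+\partial_{\vartheta_n}\Sigma_\vartheta$. The commutators drop out of $r_{jk}$ because $Ae_0=0$. Regarding $G$ as a function of $u$, we conclude that $dG(b)=i\nu_nG$.

Now take $u=w-c$ with $w=P_{\le N}\xi$. The vector field $P_{\le N}b=-P_{\le N}\partial_x\nabla\lambda_n$ is Hamiltonian on the finite-dimensional space of such $w$. It conserves $\|w\|$, because $\lambda_n$ is translation invariant. Its flow therefore preserves the law of $w$, so $\E\,dG(P_{\le N}b)=0$ and
\begin{equation}\label{stein}
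i\nu_n\E\,G(\LL_{w-c})=\E\,dG(P_{>N}b).
\end{equation}

The spectral gaps give $|dG(\phi)|\lesssim\|\phi\|_{L^\infty}$, with constants now depending on $G$. Hence $dG(P_{>N}b)=i\nu_nG-dG(P_{\le N}b)$ is always $O(N^2)$, and we may restrict to the good event. There, first-order perturbation theory, \eqref{equiv}, and the product estimate $H^{1/2}\cdot H^{1/2}\subset H^{2/5}$ give
\[
|dG(\phi)|\lea\|(\LL_u+\kappa)^{-1}T_\phi(\LL_u+\kappa)^{-1}\|\lesssim\|\phi\|_{-2/5}.
\]
The positive frequencies of $b$ are those of $-i\varphi\bar p$, and $\bar p=-P_{[1,N]}(w\bar\varphi)$. Let $J=N^{2/3}$ and $I=(N-J,N]$. The product $\bar pP_{<J}\varphi$ exceeds frequency $N$ only through $P_I\bar p=-P_I(\bar\varphi P_Iw)$. Using \eqref{sup}, $\|\varphi\|_{1/2}\lea1$, and $H^{1/4}\subset L^4$, we get
\[
\|P_{>N}b\|\lesssim\|\varphi\|_{L^4}^2\|P_Iw\|_{L^\infty}+\|P_{\geq J}\varphi\|_{L^4}\|\varphi\|_{L^4}\|w\|_{L^\infty}\lea N^{1/3}.
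\]
So \eqref{stein} is $\tO(N^{1/3-2/5})$. Letting $N\to\infty$ and using Proposition~\ref{P:limit} proves \eqref{vanish}.
\end{proof}

The linear flow $e^{\tau\KK}$ rotates each Fourier coefficient, so it also preserves $\mu$. We put
\[
\Theta_\tau=e^{\tau\KK}\circ\Psi_\tau\quad\text{and}\quad\xi^\tau(t)=\Theta_\tau^{\lfloor t/\tau\rfloor}\xi.
\]
Each $\xi^\tau(t)$ has law $\mu$.

\begin{prop}\label{P:main}
Let $w$ be a regularization at scale $N$, let $u$ solve \eqref{ILW} with $u(0)=w-c$, and let $\tau\in\{N^{-2},(2N)^{-2}\}$ and $s<-\frac12$. With overwhelming probability, $u$ is a forced trajectory and, for all $t\in[0,T]$ and $k\geq1$,
\begin{gather}
\|u(t)\|_s+\|\xi^\tau(t)\|_s\lea1,\label{m1}\\
|\xi^\tau_k(t)-Q_k(t)|+\|u_k-Q_k\|_{L^2(0,T)}\le k^4N^{-1/200}.\label{m2}
\end{gather}
Moreover, the $(j,k)$ entries of $(\LL_{u(t)}+i)^{-1}$ and $(\LL[\xi^\tau(t)]+i)^{-1}$ differ by at most $(1+j+k)^4N^{-1/200}$.
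\end{prop}

\begin{proof}
Write $\eta^j=\Theta_\tau^j\xi$. We may assume the good events for the pair $(w,P_{\le N}\xi)$ and for all pairs $(P_{\le N'}\xi,P_{\le2N'}\xi)$ with dyadic $N'\geq N$. Each $\eta^j$ has law $\mu$, and there are $O(N^2)$ relevant $j$. So we may also assume that all $\eta^j$ satisfy \eqref{recover} and $\|\eta^j\|_s+\|\eta^j\|_{-1}\lesssim\ell$.

By \eqref{equiv}, $L_{u(0)}\geq-\kappa$. Lemma~\ref{L:smooth} then gives \eqref{m1} and shows that $u$ is a forced trajectory with $f=\KK u$. By \eqref{uQ}, its defect is $\tO(M^{-1/4})$.

Define kicks by $f'(j\tau)=\tau^{-1}(1-e^{-\tau\KK})\eta^j$, so that
\[
\eta^j=\Psi_\tau\eta^{j-1}+\tau f'(j\tau).
\]
They are admissible with $F\simeq\ell$ at every scale $N'\geq N$. Let $u'$ and $u^{N'}$ be the trajectories that receive these kicks and start from the regularizations $w$ and $P_{\le N'}\xi$, respectively. By induction on $j$, Proposition~\ref{P:Psi} and \eqref{shift} show that almost surely
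\[
\LL_{u^{N'}(j\tau)}\to\LL[\eta^j]\quad\text{in the strong resolvent sense as }N'\to\infty.
\]
Summing Proposition~\ref{P:stab}(i) over dyadic scales, we find that the $(m,k)$ resolvent entries of $\LL_{u'(j\tau)}$ and $\LL[\eta^j]$ differ by at most $(1+m+k)^4N^{-1/10+o(1)}$. This holds for both $\zeta=i$ and $\zeta=z$. Since $M^2N^{-1/10}=M^{-1/2}$, combining it with \eqref{recover} and \eqref{OQ} gives
\[
|\eta^j_k-Q'_k(j\tau)|\le k^4N^{o(1)}M^{-1/2}.
\]
Also, $|f'_k(j\tau)-i\omega_k\eta^j_k|\le\tau\omega_k^2|\eta^j_k|$. So $u'$ has defect at most $N^{o(1)}M^{-1/2}$. As $M^{-1/4}=N^{-1/100}$, the remaining claims follow from Proposition~\ref{P:stab}(ii) and \eqref{uQ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
For each dyadic $N$, we apply Proposition~\ref{P:main} to the data \eqref{data} with index $N'\in[N,2N)$. By Borel--Cantelli, its conclusions almost surely hold for all large $N$. Put $\tau_N=N^{-2}$. Since \eqref{m2} holds for both $\tau_N$ and $\tau_{2N}$,
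\[
\|\xi^{\tau_N}-\xi^{\tau_{2N}}\|_{L^\infty([0,T];H^{-5})}+\|q_{N'}+c_{N'}-\xi^{\tau_N}\|_{L^2([0,T];H^{-5})}\lesssim N^{-1/200}.
\]
Interpolating with \eqref{m1}, we bound these two differences by a negative power of $N$ in $L^\infty H^s$ and $L^pH^s$, respectively, for any $s<-\frac12$ and $p<\infty$.

We define $\Phi_t\xi=\lim\xi^{\tau_N}(t)$. This has law $\mu$ and does not involve $\rho$. Its Fourier coefficients are uniform limits of the continuous functions $Q_k$. As the path is bounded in every $H^s$ with $s<-\frac12$, it is continuous in each of them. Negative times are treated in the same way, using $\Theta_{-\tau}$.

We have $\Theta_\tau^{-j}=e^{\tau\KK}\Theta_{-\tau}^je^{-\tau\KK}$. So by \eqref{lusin}, $\Theta_{\tau_N}^{t/\tau_N}\to\Phi_t$ in probability for dyadic rationals $t$ of either sign. The group law follows from \eqref{lusin}, first for dyadic rationals and then for all times by continuity.
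\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
The first assertion is part of Proposition~\ref{P:limit}. Fix $t$. For finite $J$, the operator $L^J_u$ is conjugate, under multiplication by $e_J$, to $\LL_u$ plus a fixed bounded Fourier multiplier. By Proposition~\ref{P:main} and \eqref{lusin}, it follows that for every $J<\infty$,
\begin{equation}\label{srs}
L^J_{q_N(t)}\to L^J[\Phi_t\xi]\quad\text{in the strong resolvent sense, in probability.}
\end{equation}
We pass to a subsequence along which this holds almost surely. Each $f$ in the domain of $L^J[\Phi_t\xi]$ is then a limit of vectors $f^N$ with $L^J_{q_N(t)}f^N\to L^J[\Phi_t\xi]f$. Lemma~\ref{L:smooth} and the min-max principle give
\[
\lambda_n(L[\xi])=\lim_{N\to\infty}\lambda_n(L_{q_N(t)})\le\lambda_n(L^J[\Phi_t\xi]).
\]
By \eqref{Jlim}, $\lambda_n(L[\xi])\le\lambda_n(L[\Phi_t\xi])$. The two sides have the same law, so they agree almost surely.

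By \eqref{shift}, $\lambda_0(L[\xi+m\cos x])\to-\infty$ as $m\to\infty$. The law of $\xi+m\cos x$ is equivalent to $\mu$. Hence the invariant function $\lambda_0(L[\xi])$ is not almost surely constant, and the flow is not ergodic.
\end{proof}

\section{The shallow water limit}\label{S:KdV}

From now on, $0<h\le1$ and constants are independent of $h$. They may depend on a fixed frequency $k$. We put
\[
A(n)=a_h(n)/h\quad\text{and}\quad H^h[\xi]=h^{-1}L[h\xi],
\]
where $L[\cdot]$ is built for noise strength $h\sigma$. Thus $H^h[\xi]$ is the limit operator in case (c). Note that $A(n)\simeq n\min(n,\frac1h)$ for $n>0$ and $A(n)\geq n^2$ for $n<0$.

With $E=\lambda_0(H^h[\xi])$, define
\[
\mathcal N_k(\xi,\psi)=3i\Bigl[\bigl(2Ek-\tfrac{k^2}h\bigr)\psi_k+\tfrac1h\sum_n\gamma(k-n)\xi_{k-n}\psi_n\Bigr].
\]
Since $\gamma(n)\le(1+2h|n|)\min(1,e^{2hn})$, Cauchy--Schwarz gives
\begin{equation}\label{crude}
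\tfrac1h\sum_n\gamma(k-n)|\xi_{k-n}\psi_n|\lesssim h^{-2}\|\xi\|_{-1}\|\psi\|^{1/2}\|e^{-hD}\psi\|^{1/2}.
\end{equation}
By Lemma~\ref{L:smooth}(ii) and Fatou's lemma, $\|e^{-hD}\psi\|\lesssim1$ for every ground state that occurs below.

Fix $T>0$ and let $\nu=dt+\delta_0+\delta_T$ on $[0,T]$.

\begin{lemma}\label{L:dyn}
Fix $h$. For almost every $\xi$ for which $\lambda_0(H^h[\xi])$ is simple, there is a weakly continuous $\psi:[0,T]\to L^2$ with the following properties. For $\nu$-almost every $t$, $\psi(t)$ is a normalized ground state of $H^h[u^h(t)]$. Its Fourier coefficients are absolutely continuous, and $\partial_t\psi_k=\mathcal N_k(u^h(t),\psi(t))$.
\end{lemma}

\begin{proof}
Let $u^N$ be the rescaled smooth approximations and let $\psi^N(t)$ be the ground states of $A(D)-u^N(t)$ given by Lemma~\ref{L:smooth}(iii). They satisfy the stated equation, with the mean-zero part of $u^N$ in place of $u^h$ and the corresponding eigenvalue in place of $E$. By Fubini, we may pass to a subsequence so that almost surely, for $\nu$-almost every $t$, both \eqref{srs} and Theorem~\ref{T2} hold at the rescaled time.

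Fix such a $t$ and write $\eta=u^h(t)$. Let $f^J$ be a normalized ground state of $L^J[h\eta]$. Approximating $f^J$ as in the proof of Theorem~\ref{T2}, we obtain
\[
\limsup_{N\to\infty}\bigl(1-|\la f^J,\psi^N(t)\ra|^2\bigr)\le\frac{\lambda_0(L^J[h\eta])-\lambda_0(L[h\eta])}{\lambda_1(L[h\eta])-\lambda_0(L[h\eta])}.
\]
By \eqref{Jlim}, the right-hand side tends to $0$ as $J\to\infty$. The same bound holds for the ground states of the operators built from $P_{\le N}\eta$, and these converge up to phase to that of $H^h[\eta]$. Hence so does $\psi^N(t)$.

By \eqref{crude} and Theorem~\ref{T1}, each $\psi^N_k$ is bounded in $H^1(0,T)$. So a subsequence of $\psi^N(t)$ converges weakly, uniformly in $t$. The convergence is strong at the times just considered. We may now pass to the limit in the equation by \eqref{crude}.
\end{proof}

We recall the Miura representation. Let $w$ be smooth and real with mean zero, and let $\varphi$ be a normalized ground state of $D^2-w$ with eigenvalue $E^0$. Primes now denote $x$-derivatives. Up to a constant phase $\varphi$ is positive, and $v=\varphi'/\varphi$ satisfies
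\begin{equation}\label{miura}
w=-v'-v^2-E^0,\qquad\|v\|^2=-E^0\lesssim1+\|w\|_{-1}^4.
\end{equation}
Thus $|E^0|$ controls $\|\varphi\|_1$ and $\|1/\varphi\|_{L^\infty}$. It also controls the spectral gap from below, since by the Poincar\'e inequality the gap is at least $(\min|\varphi|/\max|\varphi|)^2$. Moreover, $\|v\|_{2/5}\lesssim\|w\|_{-3/5}+|E^0|$. Lastly,
\begin{equation}\label{G}
\mathcal G(\varphi):=2\varphi'''+6E^0\varphi'+3w'\varphi=-\varphi'''+6E^0\varphi'+3(vv'+v^3)\varphi.
\end{equation}

\begin{lemma}\label{L:stat}
Let $N\simeq h^{-20}$ and $w=P_{\le N}\xi$. The following holds with overwhelming probability. The two lowest eigenvalues of $H^h[\xi]$ are within $\tO(h^{1/3})$ of those of $D^2-w$. Suppose in addition that
\begin{equation}\label{gap}
|E|\le\Gamma\quad\text{and}\quad\lambda_1(H^h[\xi])\geq E+\Gamma^{-1}.
\end{equation}
Then for each normalized ground state $\psi$ of $H^h[\xi]$ there is a normalized ground state $\varphi$ of $D^2-w$ such that, for every $k$,
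\[
\|\psi-\varphi\|+\bigl|\mathcal N_k(\xi,\psi)-i\bigl(\theta_h-\tfrac{3E}h\bigr)\psi_k-\la\mathcal G(\varphi),e_k\ra\bigr|\lea_{k,\Gamma}h^{1/12}.
\]
Here $\theta_h=\tO(1)$ is real, deterministic, and independent of $k$.
\end{lemma}

\begin{proof}
Let $H=A(D)-w+hc$. We first compare it with $D^2-w$, which also satisfies \eqref{equiv}. Apply $(H+\kappa)^{-1}$ and $(D^2-w+\kappa)^{-1}$ to two unit vectors, and call the results $f$ and $g$. By \eqref{bil}, both $A(D)f$ and $D^2g$ are $\tO(1)$ in $H^{-1/2}$. Let $K=h^{-2/3}$. By \eqref{equiv}, $P_{\geq K}f$ and $P_{\geq K}g$ are $O(K^{-1/2})$ in $H^{1/2}$, while $P_{<K}f$ and $g$ are bounded in $H^1$. As $|A(n)-n^2|\lesssim h|n|^3$ for $|n|<K$,
\[
|\la(A(D)+hc-D^2)f,g\ra|\lea h+hK+K^{-1/2}\lesssim h^{1/3}.
\]
So the two resolvents differ by $\tO(h^{1/3})$. By Proposition~\ref{P:limit}, those of $H$ and $H^h[\xi]$ differ by $\tO(h^9)$. The two lowest eigenvalues obey the same bounds. Under \eqref{gap}, we may choose ground states $\phi$ of $H$ and $\varphi$ of $D^2-w$ with
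\[
\|\psi-\phi\|\lea h^9\quad\text{and}\quad\|\phi-\varphi\|\lea h^{1/3}.
\]

We have $\|\xi-w\|_{-1}\lea h^8$ by \eqref{sup}. So by \eqref{crude}, replacing $(\xi,\psi)$ by $(w,\phi)$ in $\mathcal N_k$ costs $\tO(h)$. Write $\gamma=1+hm$. Then $m$ is $2$-Lipschitz, $m(n)=n+O(hn^2)$, and $|m(n)|\le\frac1h$ for $n<0$. Using the eigenvalue equation for $\phi$ and $A(k)=k^2-\frac23hk^3+O(h^2)$, we find
\begin{equation}\label{Nk}
\mathcal N_k=3i\Bigl[\bigl(2Ek-\tfrac23k^3+c-\tfrac Eh\bigr)\phi_k+\sum_nm(k-n)\overline{w_{n-k}}\phi_n\Bigr]+\tO(h).
\end{equation}

Let $J\simeq h^{-1/6}$ be dyadic. We may assume $J>2|k|$. For dyadic $K\in[J,2N]$, the eigenvalue equation and \eqref{bil} give
\[
\|P_K(A(D)\phi-wP_{<K}\phi)\|\lea1.
\]
The weight $\chi_k(n)=m(k-n)/A(n)$ is $O(1/|n|)$. Hence the frequencies $K\le|n|<2K$ contribute to the sum in \eqref{Nk} the amount
\[
\sum_{|j|<K}\phi_j\sum_{K\le|n|<2K}\chi_k(n)w_{n-j}\overline{w_{n-k}}+\tO(K^{-1/2}).
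\]
By \eqref{chaos}, we may replace the inner sum by its expectation, which leaves only $j=k$. Since $|\chi_k(n)-\chi_0(n)|\lesssim1/A(n)$, summing in $K$ gives
\[
\sum_{|n|\geq J}m(k-n)\overline{w_{n-k}}\phi_n=\theta\phi_k+\tO(J^{-1/2}),\qquad\theta=\sigma^2\sum_{J\le|n|\le N}\chi_0(n).
\]
The same argument applies to $\varphi$, with $m(n)$ and $A(n)$ replaced by $n$ and $n^2$. In that case $\theta=0$ by symmetry.

The frequencies $|n|<J$ in these two sums differ by $\tO(hJ^{5/2}+h^{1/3}J^{3/2})$. Altogether, the sum in \eqref{Nk} equals $\la(Dw)\varphi,e_k\ra+\theta\phi_k+\tO(h^{1/12})$. This proves the lemma with $\theta_h=3(c+\theta)$.
\end{proof}

We use the following theorem of Molinet, Pilod, and Vento \cite{MPV}: the real modified KdV equation is locally well-posed in $H^{1/3}(\T)$, and uniqueness holds among all distributional solutions in $C_tH^{1/3}$.

\begin{proof}[Proof of Theorem~\ref{T3}]
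We treat $t=T>0$; negative times are identical. Each $u^h(T)$ has law $\mu$. By interpolation and uniform integrability, it therefore suffices to prove convergence in probability in $H^{-1}$. Suppose instead that along some sequence $h\to0$,
\begin{equation}\label{contra}
\|u^h(T)-\Phi_T^{\rm KdV}u^h(0)\|_{-1}>\eps
\end{equation}
with probability greater than $\eps$. We may assume $\sum h<\infty$ along this sequence.

Let $Z_h$ be the set of times at which $u^h(t)$ lies outside the event of Lemma~\ref{L:stat}. By invariance, $\nu(Z_h)<h^{10}$ with probability tending to one; in that case $0,T\notin Z_h$. By invariance, Lemma~\ref{L:stat}, and the remarks following \eqref{miura}, we can choose $\Gamma$ so that \eqref{gap} and
\begin{equation}\label{moments}
\|u^h\|_{L^{300}(\nu;H^{-3/5})}\le\Gamma
\end{equation}
hold with probability at least $1-\eps/2$ for small $h$. For each small $h$, we fix a sample that has all these properties, satisfies \eqref{contra}, and satisfies the conclusion of Lemma~\ref{L:dyn}. By Theorem~\ref{T2}, we may also assume that the eigenvalues of $H^h[u^h(t)]$ equal those of $H^h[u^h(0)]$ for $\nu$-almost every $t$. In particular, \eqref{gap} persists, with a time-independent lowest eigenvalue $E^h$.

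Let $\psi^h$ be the function from Lemma~\ref{L:dyn}, multiplied by $\exp(-it(\theta_h-3E^h/h))$. For $t\notin Z_h$, let $\varphi^h(t)$ be the ground state given by Lemma~\ref{L:stat} and let $v^h(t)$ be its logarithmic derivative. On $Z_h$ we set $v^h=0$, and we use \eqref{crude} and \eqref{moments} to bound the equation. This gives, for each $k$,
\[
\partial_t\psi^h_k=\mathbf 1_{t\notin Z_h}\la\mathcal G(\varphi^h),e_k\ra+o(1)\quad\text{in }L^1(0,T).
\]
By \eqref{miura}, $\|\varphi^h\|_1$, $\|1/\varphi^h\|_{L^\infty}$, and $\|v^h\|$ are uniformly bounded, and $v^h$ is bounded in $L^{300}(\nu;H^{2/5})$. By \eqref{G}, the first term on the right is then bounded in $L^{100}(0,T)$.

By Arzel\`a--Ascoli, along a subsequence $E^h\to E$ and $\psi^h(t)\to\psi(t)$ weakly for every $t$, with $\psi$ weakly continuous. For $\nu$-almost every $t$ we have $t\notin Z_h$ eventually. For such $t$, $\varphi^h(t)\to\psi(t)$ weakly in $H^1$, and so $v^h(t)\to v(t):=\psi'/\psi$ weakly in $L^2$. Interpolation upgrades this to strong convergence in $L^{300}(\nu;H^{1/3})$. As $H^{1/3}\subset L^6$, we may pass to the limit in \eqref{G}:
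\[
\partial_t\psi+\psi'''=6E\psi'+3\bigl(\tfrac12(v^2)'+v^3\bigr)\psi.
\]
The right-hand side lies in $L^1_tH^{-1}$, while $\psi$ and $1/\psi$ are bounded in $H^1$.

Mollify this equation in $x$ and divide by the mollified function $\tilde\psi$, which does not vanish. With $\tilde v=\tilde\psi'/\tilde\psi$, we have $\tilde\psi'''/\tilde\psi=\tilde v''+\frac32(\tilde v^2)'+\tilde v^3$. Differentiating in $x$ and removing the mollifier yields
\[
\partial_tv=-v'''+2(v^3)'+6Ev'.
\]
In particular, $v\in L^{100}_tH^{2/5}\cap W^{1,100}_tH^{-3}$. The Gagliardo--Nirenberg inequality in time gives $\sup_t\|P_Kv\|\lesssim K^{-0.366}$, and so $v\in C([0,T];H^{1/3})$.

Up to a translation, $v$ solves the modified KdV equation. By \cite{MPV}, it is a limit in $C([0,T];H^{1/3})$ of smooth solutions. The Miura map sends these to smooth solutions of \eqref{KdV}. Hence $u=-v'-v^2-E$ satisfies $u(T)=\Phi_T^{\rm KdV}u(0)$. Finally, \eqref{miura} and \eqref{moments} show that $u^h(t)\to u(t)$ in $H^{-1}$ for $t=0$ and $t=T$. As $\Phi_T^{\rm KdV}$ is continuous, this contradicts \eqref{contra}.
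\end{proof}

\end{document}
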